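# Sparsity as a Sensitivity Model: Exact Limits of Doubly Robust Inference with High-Dimensional Confounders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much can be learned about an average treatment effect from $n$ observations on $d$ covariates when either the propensity score or the outcome regression is an $s$-sparse logistic model. We show that sparsity acts as a sensitivity model. It leaves the same uncertainty as an unmeasured confounder whose conditional mutual information with the treatment and the outcome is at most $r=s\log d/n$. We construct doubly robust confidence bounds that, given an accurate pilot fit, attain the sharp bounds of this sensitivity model plus the semiparametrically efficient sampling margin. We prove that no honest bound can improve on them when the irrelevant covariates are least favorable, even if both models are assumed correct. We also find the minimax confidence radius, including its constant. The results hold for $\log n=o(\log d)$ and all bounded $r$, so they cover the root-$n$ regime, its boundary, slower rates, and the regime in which consistent estimation is impossible. They require no eigenvalue or tail conditions, and they extend to libraries of black-box models and to dynamic treatment regimes.

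## 1 Introduction

Adjustment for many potential confounders usually rests on a sparsity assumption. Ning, Peng and Imai (2020) obtained confidence intervals for the average treatment effect (ATE) that remain valid when only one of two sparse working models is correct. Like other methods of this kind, theirs needs $s\log d$ to be small relative to $n^{1/2}$. In applications the two numbers are often comparable. To our knowledge, the precision attainable in that case has been characterized only up to unspecified constants, which does not tell an analyst what interval to report.

In this paper, we give an asymptotically exact answer. Let $r=s\log d/n$. Let $B^+(r)$ be the largest amount by which an *unmeasured* confounder $U$ satisfying
$$I(U;T,Y\mid X)\le r$$
could raise the ATE $\mu$. We show that the best honest upper confidence bound behaves like
$$\mu+B^+(r)+(V/n)^{1/2}\{z_{1-\alpha}+N(0,1)\},$$
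where $V$ is the efficiency bound of Hahn (1998). Thus, even when every confounder is measured, not knowing which ones matter has the same cost as a specific amount of hidden confounding. We then find the minimax confidence radius. It is asymptotically the same whether one model or both are assumed correct, so double robustness has no first-order cost.

Our work relates to three strands of research. The first concerns root-$n$ inference under sparsity (Belloni et al., 2014; Farrell, 2015; Chernozhukov et al., 2018; Tan, 2020). Athey et al. (2018) and Wang and Shah (2024) each leave one specified model unrestricted, and Liu et al. (2023) do not need to know which one.

The second concerns minimax rates beyond the root-$n$ regime. Cai and Guo (2017) found the order $n^{-1/2}+s\log d/n$ for a linear regression coefficient. Gu et al. (2026), Gu (2026), and Hu and Simchi-Levi (2026) obtained optimal rates for black-box nuisance classes.

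The third is sensitivity analysis (Rosenbaum and Rubin, 1983; Cinelli and Hazlett, 2020). Other restrictions based on divergences or mutual information have been proposed by Jin et al. (2022) and Breunig (2026). In that literature the analyst postulates the restriction. Here both its form and its size are derived from $(n,d,s)$.

Throughout, logarithms are natural, $H$ is Shannon entropy, and $\mathrm{KL}$ is Kullback–Leibler divergence. For a function $f$ and a distribution $p$ on a finite set, $\langle f,p\rangle=\sum_o f(o)p(o)$. We write $\|\cdot\|$ for the Euclidean norm, $\mathbb P_n$ for the sample average, and $\|f\|_n^2=\mathbb P_nf^2$. We fix $\alpha\in(0,1/2)$ and put $z=\Phi^{-1}(1-\alpha)$ and $\delta_n=n^{-1/2}+r$. Constants $C$ do not depend on $(n,d,s)$ or on the data distribution.

## 2 The Proposed Methodology

### 2.1 Setup

We observe $n$ independent copies of $(X,O)$, where $X\in\mathbb R^d$ and $O=(T,Y)$. The treatment $T$ and the outcome $Y=Y(T)$ are binary. A distribution $p$ of $O$ is a vector in $\mathbb R^4$, described by $\pi=P(T=1)$ and $m_t=E(Y\mid T=t)$. Fix $c,c'\in(0,1/2)$ and define
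$$\Delta=\{p:\ \pi\in[c,1-c],\ \ m_0,m_1\in[c',1-c']\},\qquad F(p)=m_1-m_0 .$$
The set $\Delta$ is compact and convex. Let $p(x)$ be the distribution of $O$ given $X=x$. Under unconfoundedness the ATE is $\mu=EF(p(X))$. The working models are
$$\operatorname{logit}\pi(x)=\beta_0+\beta^\top x,\qquad \|\beta\|_0\le s,\tag{1}$$
$$\operatorname{logit}m_t(x)=\theta_{t,0}+\theta_t^\top x\quad(t=0,1),\qquad |\operatorname{supp}\theta_0\cup\operatorname{supp}\theta_1|\le s.\tag{2}$$

For $q\in\Delta$ with coordinates $(\pi,m_0,m_1)$, the augmented inverse probability weighting (AIPW) score of Robins et al. (1994) is
$$g_q(O)=m_1-m_0+\frac{T(Y-m_1)}{\pi}-\frac{(1-T)(Y-m_0)}{1-\pi}.$$
The map $p\mapsto\langle g_q,p\rangle$ is the tangent plane of $F$ at $q$. If $p$ has coordinates $(\pi',m_0',m_1')$, the remainder is
$$R(p,q):=F(p)-\langle g_q,p\rangle=-(\pi'-\pi)\Big\{\frac{m_1'-m_1}{\pi}+\frac{m_0'-m_0}{1-\pi}\Big\}.\tag{3}$$
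Hahn's bound is $V=\operatorname{Var}\{g_{p(X)}(O)\}$. It is bounded away from zero when $p(X)\in\Delta$.

A *slice* is a subset of $\Delta$ obtained by fixing either $\pi$ or $(m_0,m_1)$. Slices are compact and convex. By (3),
$$R(p,q)=0\quad\text{whenever $p$ and $q$ lie in the same slice.}\tag{4}$$
A *candidate* $j$ is a choice of coefficients in either (1) or (2). It assigns a slice $\mathcal C_j(x)$ to each $x$. In defining this slice, we round the modeled probabilities to a grid of $n^2+1$ equally spaced points in their allowed interval.

### 2.2 Confounding with an Information Budget

Suppose that treatment were ignorable only given $(X,U)$, with $U$ unmeasured. Let $S$ be the distribution of $O$ given $(X,U)$. Then $E(S\mid X)=p(X)$, the true effect is $EF(S)$, and $I(U;T,Y\mid X)=E\,\mathrm{KL}(S\|p(X))$. This motivates the following definition.

**Definition 1 (Sensitivity Bounds).** Let $\nu$ be the distribution of $p(X)$. A *spread* of $\nu$ is a pair $(p,S)$ of $\Delta$-valued random variables with $p\sim\nu$ and $E(S\mid p)=p$. Define
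$$B^\pm(\nu,r)=\sup\big\{\pm E[F(S)-F(p)]:\ (p,S)\text{ is a spread of }\nu,\ \ E\,\mathrm{KL}(S\|p)\le r\big\},$$
$$W(r)=\tfrac12\sup_\nu\{B^+(\nu,r)+B^-(\nu,r)\}.$$

Thus $[\mu-B^-,\mu+B^+]$ is the sharp interval of effects for budget $r$, and $W(r)$ is its largest possible half-width. We compute these quantities by concavification with an entropy cost, as in Gentzkow and Kamenica (2014). For $\rho\ge0$, let
$$\Gamma^\pm_\rho(q)=\sup_{ES=q}E\{\pm R(S,q)-\rho\,\mathrm{KL}(S\|q)\}.$$
This is the gap at $q$ between $\pm F+\rho H$ and its concave envelope on $\Delta$. It is nonnegative and bounded, and it is convex, Lipschitz and nonincreasing in $\rho$. Put
$$w=c(1-c),\qquad \kappa=\frac{(1-3w)^{1/2}}{2w},\qquad \bar V=\frac1{4w}.$$

**Proposition 1 (Computing the Bounds).**

(a) For all $p,q\in\Delta$, we have $|R(p,q)|\le\kappa\,\mathrm{KL}(p\|q)$ and $\langle g_q^2,q\rangle\le\bar V$.

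(b) $B^\pm(\nu,r)$ is concave and nondecreasing in $r$, and for $r>0$,
$$B^\pm(\nu,r)=\min_{0\le\rho\le\kappa}\Big\{\int\Gamma^\pm_\rho\,d\nu+\rho r\Big\}\le\kappa r .$$

(c) For $r>0$, $W(r)=\min_{0\le\rho\le\kappa}\{\frac12\sup_q(\Gamma_\rho^++\Gamma_\rho^-)(q)+\rho r\}$. Moreover, $W(r)/r\to\kappa$ as $r\to0$.

(d) If $\nu$ is fixed and concentrated on the interior of $\Delta$, then as $r\to0$,
$$\frac{B^\pm(\nu,r)}{r}\ \to\ \operatorname*{ess\,sup}_{q\sim\nu}\ \sup_{p\in\Delta,\,p\ne q}\frac{\pm R(p,q)}{\mathrm{KL}(p\|q)}.$$

### 2.3 Doubly Robust Confidence Bounds

Fix a compact convex set $K$ in the interior of $\Delta$. We construct an upper bound $\hat\mu^+$. The lower bound $\hat\mu^-$ is obtained by applying the same steps to $-F$ and changing the sign of the result.

**Step 1:** Use $o(n)$ observations to fit any pilot estimate $q(x)\in K$ of $p(x)$. Set aside $n_0=\lceil n^{3/4}\rceil$ further covariate vectors $X_i'$. Losing $o(n)$ observations affects none of our statements, so we keep writing $n$ for the number that remain.

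**Step 2:** Choose $\hat\rho\in\{\kappa k/n:1\le k\le n\}$ to minimize $n_0^{-1}\sum_i\Gamma^+_\rho(q(X_i'))+\rho r$.

**Step 3:** Let $a_x\in\mathbb R^4$ be the shortest minimizer of $\langle a,q(x)\rangle$ subject to
$$\langle a,p\rangle\ge F(p)+\hat\rho H(p)\quad\text{for all }p\in\Delta .$$
For each candidate $j$, define
$$p_{j,x}=\operatorname*{argmax}_{p\in\mathcal C_j(x)}\{F(p)+\hat\rho H(p)-\langle a_x,p\rangle\},\qquad A_j(x,o)=a_x(o)+\hat\rho\log p_{j,x}(o).$$

**Step 4:** With $\hat\sigma_j^2=\mathbb P_nA_j^2-(\mathbb P_nA_j)^2$, report
$$\hat\mu^+=\max_j\{\mathbb P_nA_j+z\hat\sigma_jn^{-1/2}\}+n^{-2/3}.$$

Step 2 sets the price of information. Step 3 completes each candidate to a full distribution. The completion ensures that, if the candidate is correct, the mean of $A_j$ is at least $\mu$ up to rounding error, whatever the unmodeled component may be. Step 4 is an extreme bounds analysis in the sense of Leamer (1983), applied to these scores.

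When $\Gamma^+_{\hat\rho}(q(x))=0$, the score is $A_j=g_{q(x)}+\hat\rho\log\{p_{j,x}/q(x)\}$. Apart from the sampling margin, the bound is then the AIPW estimate plus a multiple of a maximized log likelihood ratio.

## 3 Theoretical Properties of the Proposed Bounds

### 3.1 Assumptions

**Assumption 1 (Unconfoundedness).** $\{Y(0),Y(1)\}$ is independent of $T$ given $X$.

**Assumption 2 (Overlap and boundedness).** $p(X)\in\Delta$ almost surely.

**Assumption 3 (One sparse model).** At least one of (1) and (2) holds.

**Assumption 4 (Dimension).** $s\ge1$, $\log n=o(\log d)$, and $r=s\log d/n=O(1)$.

Let $\mathcal P_\cup$ be the set of distributions satisfying Assumptions 1–3. The covariate distribution is unrestricted, and the misspecified component need not have a sparse approximation. Let $\mathcal P_\cap\subset\mathcal P_\cup$ consist of the distributions under which each of $\pi,m_0,m_1$ is a logistic regression on at most $s$ covariates. An upper bound $\tilde\mu$ is *honest* on $\mathcal P$ if
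$$\liminf_n\inf_{P\in\mathcal P}P(\mu\le\tilde\mu)\ge1-\alpha .$$

### 3.2 Equivalence with the Sensitivity Model

**Theorem 1 (Honesty and Attainment).** Suppose that Assumption 4 holds.

(a) For any pilot, $\hat\mu^+$ is honest on $\mathcal P_\cup$.

(b) Consider any sequence of distributions with $p(X)\in K$ and $E_X\|q(X)-p(X)\|^2=o_p(\delta_n)$. Then
$$\hat\mu^+\le\mu+B^+(\nu,r)+(V/n)^{1/2}(z+Z_n)+o_p(\delta_n),$$
where $Z_n=(n/V)^{1/2}\{\mathbb P_ng_{p(X)}(O)-\mu\}\to_dN(0,1)$.

If $r$ is bounded away from zero, part (b) asks only for a consistent pilot. In general it covers the case in which $s$ is a conservative bound. For example, suppose that a pilot fitted to $n_1$ observations has squared error $O_p(s_0\log d/n_1)$, with $s_0=o(s+n^{1/2}/\log d)$. The condition then holds for a suitable $n_1=o(n)$.

Part (b) implies that, for all $u\ge0$ and $\epsilon>0$,
$$\liminf_nP\big\{\hat\mu^+\le\mu+B^+(\nu,r)+u(V/n)^{1/2}+\epsilon\delta_n\big\}\ge\Phi(u-z).$$
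The next theorem shows that this guarantee cannot be improved for any underlying study.

**Theorem 2 (Optimality).** Suppose that Assumption 4 holds. Take any sequence of distributions of $(X^\circ,O)$ with $\dim X^\circ\le d/2$ and $p(X^\circ)\in K$. One can extend $X^\circ$ to $X\in\mathbb R^d$ by covariates that are independent of $O$ given $X^\circ$, so that the resulting distributions $P_n$ have the following property. For every upper bound $\tilde\mu$ that is honest on $\mathcal P_\cap$, and for all $u\ge0$ and $\epsilon>0$,
$$\limsup_nP_n\big\{\tilde\mu\le\mu+B^+(\nu,r)+u(V/n)^{1/2}-\epsilon\delta_n\big\}\le\Phi(u-z).$$
The extension does not depend on $\alpha$, and the symmetric statement for lower bounds holds under the same $P_n$.

When $s\log d=o(n^{1/2})$, the two theorems reduce to semiparametric efficiency. When $s\log d\asymp n^{1/2}$, they give the exact allowance for bias that must be added to the efficient margin. For larger $s$ that allowance dominates. When $s\log d\asymp n$, the effect is in effect only partially identified.

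**Corollary 1 (Partial Identification).** In Theorem 2, let the distribution of $(X^\circ,O)$ be fixed, let $r\to r_\infty>0$, and let the pilot be consistent. Then, in $P_n$-probability,
$$[\hat\mu^-,\hat\mu^+]\ \to\ [\mu-B^-(\nu,r_\infty),\ \mu+B^+(\nu,r_\infty)].$$
Any interval whose endpoints are honest on $\mathcal P_\cap$ contains any given compact subset of the interior of this limit with probability at least $1-2\alpha-o(1)$.

**Remark 1 (When Sparsity Is Uninformative).** The information $I(U;T,Y\mid X)$ never exceeds $\log4$. Once $s\log d\ge n\log4$, the limit in Corollary 1 is the interval that allows *arbitrary* unmeasured confounding within $\Delta$. This quantifies the curse of dimensionality described by Robins and Ritov (1997).

### 3.3 The Exact Minimax Radius

We now consider the worst case over the model, with no pilot. Let $\chi_n(\mathcal P)$ be the infimum of the numbers $\chi$ for which some estimator $\hat\mu$, possibly randomized, satisfies
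$$P(\hat\mu-\mu>\chi)\le\alpha\quad\text{and}\quad P(\hat\mu-\mu<-\chi)\le\alpha\qquad\text{for all }P\in\mathcal P .$$

**Theorem 3 (Exact Minimax Radius).** Under Assumption 4, for both $\mathcal P=\mathcal P_\cup$ and $\mathcal P=\mathcal P_\cap$,
$$\chi_n(\mathcal P)=\{1+o(1)\}\big\{W(r)+z(\bar V/n)^{1/2}\big\}.$$
In particular, if $s\log d=o(n)$, then
$$\chi_n(\mathcal P)=\{1+o(1)\}\Big\{\frac{(1-3w)^{1/2}}{2w}\cdot\frac{s\log d}{n}+\frac{z}{2(wn)^{1/2}}\Big\}.\tag{5}$$
If $s^2\log d=o(n)$, then (5) also holds for the submodel of $\mathcal P_\cap$ in which $X$ is uniform on $\{-1,1\}^d$ and the three regressions use the same $s$ covariates.

The last condition includes the boundary $s\log d\asymp n^{1/2}$. There, a problem with correct models and known independent covariates is asymptotically as hard as one with a single correct model and arbitrary covariates. For $c=0.1$ and $\alpha=0.025$, the two terms of (5) are equal when $s\log d\approx0.7n^{1/2}$.

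**Remark 2 (Bounded Outcomes).** Theorems 1(a) and 3 also hold for $Y\in[0,1]$. Replacing $Y$ by a Bernoulli draw with mean $Y$ preserves all regressions, and binary outcomes form a submodel.

### 3.4 Comparison with the Related Work

Ning et al. (2020) and Tan (2020) require eigenvalue conditions, $s\log d=o(n^{1/2})$, and a sparse limit for the misspecified model. Liu et al. (2023) remove the last requirement and identify lower bounds with tight constants as an open direction. Theorem 3 gives the worst-case constant in their root-$n$ regime and beyond it.

The results of Cai and Guo (2017), Gu et al. (2026), Gu (2026), and Hu and Simchi-Levi (2026) are sharp up to multiplicative constants. The last three also allow approximation error, which we do not treat. Our upper and lower bounds have ratio tending to one. They also describe the limit when $s\log d\asymp n$, where a rate says only that the error does not vanish. Theorem 2 may be viewed as an exact causal counterpart of Cai and Guo's theorem that honest intervals cannot adapt to sparsity.

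Armstrong et al. (2020) construct optimal bias-aware intervals in linear regression under a convex bound on the size of the coefficients. Our parameter space is not convex, and no such bound is supplied.

## 4 General Functionals and Libraries of Models

The equivalence does not depend on the logistic link or on the ATE. Let $O$ take finitely many values. Let $\Delta$ be a compact convex set of strictly positive distributions with nonempty interior. Let $F$ be a smooth function near $\Delta$ that is not affine on $\Delta$. Define $g_q$ by the tangent plane of $F$ at $q$, and put $\kappa=\sup|R|/\mathrm{KL}$, which is finite.

A *library* consists of $N$ candidates. Each assigns to every $x$ a compact convex set $\mathcal C_j(x)\subset\Delta$ on which $F$ is affine. The model states that $p(X)\in\mathcal C_j(X)$ almost surely for some $j$, and the target is $\mu=EF(p(X))$.

**Theorem 4 (General Equivalence).** Put $r=\log N/n$. Suppose that $\log n=o(\log N)$, $r=O(1)$, and $V$ is bounded away from zero. Then Theorem 1 holds for every library, with $\mathcal P_\cup$ replaced by its model. The conclusion of Theorem 2 holds for some appended covariates and some library of fully specified distributions, with $\mathcal P_\cap$ replaced by its model.

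One example is a collection of black-box propensity and outcome fits, of which at least one is correct. Another is the value of a dynamic treatment regime with high-dimensional baseline covariates and discrete follow-up data, where $F$ is the g-formula. Fixing all treatment probabilities defines a convex set on which $F$ is linear. Fixing all covariate and outcome transitions defines a convex set on which $F$ is constant.

## 5 Discussion

An analyst who assumes sparsity $s$, and nothing about the covariate distribution, should report a sensitivity analysis with budget $s\log d/n$.

Our results have three limitations. First, they concern statistical rather than computational limits. Step 4 is a best subset search, and the estimator in Theorem 3 is obtained from a minimax theorem. Second, exactness requires $d$ to grow faster than any power of $n$. The proof of Theorem 1(a) places no restriction on $d$, but we do not determine the exact constant when $d$ is a fixed power of $n$. Third, Theorem 2 uses least favorable irrelevant covariates, and a particular known design may permit shorter intervals.

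## Supplementary Material: Proofs

We use the following form of the minimax theorem (Fan, 1953). If a function is convex and continuous in its first argument on a compact convex set, and concave in its second argument on a convex set, then its min-sup equals its sup-min.

### A. Proof of Proposition 1

(a) Let $v$ be a tangent direction at $q$, inducing changes $(\dot\pi,\dot m_0,\dot m_1)$, and let $\sigma_t^2=m_t(1-m_t)$. By (3),
$$D^2F(q)[v,v]=-2\dot\pi\Big(\frac{\dot m_1}{\pi}+\frac{\dot m_0}{1-\pi}\Big),$$
while
$$-D^2H(q)[v,v]=\frac{\dot\pi^2}{\pi(1-\pi)}+\frac{\pi\dot m_1^2}{\sigma_1^2}+\frac{(1-\pi)\dot m_0^2}{\sigma_0^2}.$$
The extreme values of the ratio of these forms are $\pm\kappa(q)$, where
$$\kappa(q)^2=\frac{\sigma_1^2(1-\pi)}{\pi^2}+\frac{\sigma_0^2\pi}{(1-\pi)^2}\le\kappa^2 .$$
Equality holds at the point $q^*$ with $\pi=c$ and $m_0=m_1=1/2$. Since $R$ and $\mathrm{KL}$ are the first-order Taylor remainders of $F$ and $-H$, integration along the segment from $q$ to $p$ gives the first claim. For the second, Cauchy–Schwarz gives
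$$\langle g_q^2,q\rangle=\frac1{4\pi(1-\pi)}-\frac{(m_1-\frac12)^2}{\pi}-\frac{(m_0-\frac12)^2}{1-\pi}+(m_1-m_0)^2\le\bar V .$$

(b) Monotonicity is immediate, and mixing two spreads proves concavity. For any spread, $E[F(S)-F(p)]=ER(S,p)$, so $B^\pm\le\kappa r$ by (a). Optimizing the spread separately for each value of $p$ gives
$$\sup_{r'\ge0}\{B^\pm(\nu,r')-\rho r'\}=\int\Gamma_\rho^\pm\,d\nu\qquad(\rho\ge0).$$
The supremum is attained at $r'=r$ when $\rho$ is a supergradient of $B^\pm(\nu,\cdot)$ at $r$. Any such supergradient lies in $[0,\kappa]$.

(c) The map $Y\mapsto1-Y$ preserves $\Delta$ and $H$ and changes the sign of $F$. Let $\nu'$ be the symmetrization of $\nu$ under this map. By (b),
$$B^+(\nu',r)=B^-(\nu',r)=\min_\rho\Big\{\tfrac12\int(\Gamma^+_\rho+\Gamma^-_\rho)\,d\nu+\rho r\Big\}\ge\tfrac12(B^++B^-)(\nu,r).$$
Take the supremum over $\nu$ and apply the minimax theorem.

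For an interior point $q$, choose directions $v^\pm$ with
$$-D^2H(q)[v^\pm,v^\pm]=1,\qquad D^2F(q)[v^\pm,v^\pm]=\pm\kappa(q).\tag{6}$$
Consider $S=q+t\xi v^\pm$, with $\xi$ a fair sign and $t\to0$. These spreads show that, if $\nu$ is the point mass at $q$, then
$$B^\pm(\nu,r)\ge\{1-o(1)\}\kappa(q)r\qquad(r\to0).\tag{7}$$
Letting $q\to q^*$ proves that $W(r)/r\to\kappa$.

(d) At an interior point $q$, we have $\Gamma^\pm_\rho(q)=0$ if and only if the tangent plane at $q$ majorizes $\pm F+\rho H$. This means that $\pm R(\cdot,q)\le\rho\,\mathrm{KL}(\cdot\|q)$ on $\Delta$. Hence $\int\Gamma^\pm_\rho d\nu$ vanishes exactly when $\rho$ is at least the stated essential supremum. The claim follows from (b) and monotonicity in $\rho$. ∎

### B. Proof of Theorem 1

On any $n$ covariate vectors, the candidates produce at most $e^L$ distinct sequences of slices, where
$$L=s\log d+Cs\log n=\{1+o(1)\}nr .\tag{8}$$
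Indeed, there are at most $d^s$ supports of size $s$. For each support, the rounded values are determined by the signs of $O(n^3)$ affine functions of at most $2s+2$ coefficients. Such an arrangement has at most $n^{Cs}$ sign patterns.

Write $\Gamma_\rho=\Gamma^+_\rho$.

**Lemma 1.** Let $K$ be any compact subset of the interior of $\Delta$, and let $\rho\in[0,\kappa]$ and $p,q\in K$. Let $a$ minimize $\langle a,q\rangle$ subject to $\gamma:=\langle a,\cdot\rangle-F-\rho H\ge0$ on $\Delta$. Then
$$\|a\|\le C,\qquad\|a+\rho\log p-g_p\|^2\le C\gamma(p),\qquad\gamma(p)^{1/2}\le\Gamma_\rho(q)^{1/2}+C\|p-q\|.$$
In particular, $\Gamma_\rho^{1/2}$ is Lipschitz on $K$, uniformly in $\rho$.

*Proof.* The concave envelope is the infimum of the affine majorants, so $\gamma(q)=\Gamma_\rho(q)$. The function $\langle a,\cdot\rangle$ is bounded above at $q$ and bounded below on a ball of fixed radius around $q$. Hence $\|a\|\le C$, and $\gamma$ and its first two derivatives are bounded on $\Delta$.

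For a large constant $C'$, the point $p-\nabla\gamma(p)/C'$ lies in $\Delta$. The value of $\gamma$ there is at most $\gamma(p)-\|\nabla\gamma(p)\|^2/(2C')$. Since $\gamma\ge0$, we obtain
$$\|\nabla\gamma(p)\|^2\le C\gamma(p).$$
The vector $a+\rho\log p-g_p$ represents the tangent plane of $\gamma$ at $p$. Its norm is therefore at most $C\{\gamma(p)+\|\nabla\gamma(p)\|\}\le C\gamma(p)^{1/2}$.

Taylor expansion at $q$ gives $\gamma(p)\le\gamma(q)+C\gamma(q)^{1/2}\|p-q\|+C\|p-q\|^2$, which is the third inequality. The last claim follows because $\Gamma_\rho(p)\le\gamma(p)$. ∎

*Proof of part (a).* Fix $j$ and $x$, and write $\tilde p=p_{j,x}$. The objective in Step 3 is strictly concave on the slice and is nonpositive. By first-order optimality, for every $p\in\mathcal C_j(x)$,
$$\langle g_{\tilde p}-\hat\rho\log\tilde p-a_x,\,p\rangle\le\langle g_{\tilde p}-\hat\rho\log\tilde p-a_x,\,\tilde p\rangle\le0 .$$
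By (4), $\langle g_{\tilde p},p\rangle=F(p)$. Hence $\langle A_j(x,\cdot),p\rangle\ge F(p)$ throughout $\mathcal C_j(x)$.

Let $j$ be the true candidate, and condition on the observations used in Steps 1 and 2. The variables $A_j(X_i,O_i)$ are i.i.d. and bounded by $C$. Their mean is at least $\mu-Cn^{-2}$, where the error comes from rounding. Let $\sigma^2$ be their variance.

If $\sigma\le n^{-1/5}$, Chebyshev's inequality shows that the term $n^{-2/3}$ gives coverage tending to one. If $\sigma>n^{-1/5}$, the Berry–Esseen error is $O\{(\sigma n^{1/2})^{-1}\}$, and $\hat\sigma_j^2/\sigma^2-1$ is of the same order in probability. The coverage is then at least $1-\alpha-o(1)$. Both bounds are uniform over $\mathcal P_\cup$.

*Proof of part (b).* Define
$$h(x,\cdot)=a_x+\hat\rho\log p(x)-g_{p(x)},\qquad\ell_j(x,\cdot)=\log\{p_{j,x}/p(x)\}.$$
Then $A_j=g_{p(X)}+h+\hat\rho\ell_j$, and uniformly in $j$,
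$$\hat\sigma_j\le V^{1/2}+o_p(1)+\|h\|_n+\hat\rho\|\ell_j\|_n .$$

*The term $h$.* Let $\bar\gamma$ be the mean of $h$ given the observations set aside. It is the mean over $X$ of the gap $\gamma(p(X))$ in Lemma 1. Let $\hat\Gamma(\rho)$ be the average in Step 2, let $\bar\Gamma(\rho)=E_X\Gamma_\rho(q(X))$, and let $e^2=E_X\|q(X)-p(X)\|^2$. Bernstein's inequality and a union bound show that, with probability tending to one,
$$|\hat\Gamma(\rho)^{1/2}-\bar\Gamma(\rho)^{1/2}|\le C(\log n/n_0)^{1/2}$$
at all grid points. Lemma 1 and Minkowski's inequality give
$$\Big|\bar\Gamma(\rho)^{1/2}-\Big(\int\Gamma_\rho\,d\nu\Big)^{1/2}\Big|\le Ce,\qquad\bar\gamma^{1/2}\le\bar\Gamma(\hat\rho)^{1/2}+Ce .$$
Both $e^2$ and $\log n/n_0$ are $o_p(\delta_n)$.

Round the minimizer in Proposition 1(b) up to the grid. This raises the population objective by at most $\kappa r/n$. Comparing $\hat\rho$ with that grid point, and using $B^+\le\kappa\delta_n$, we get
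$$\bar\gamma+\hat\rho r\le B^+(\nu,r)+o_p(\delta_n).\tag{9}$$
Lemma 1 also bounds the conditional second moment of $h$ by $C\bar\gamma$. Therefore
$$\mathbb P_nh+z\|h\|_nn^{-1/2}=\bar\gamma+O_p\{(\delta_n/n)^{1/2}\}=\bar\gamma+o_p(\delta_n).\tag{10}$$

*The terms $\ell_j$.* These functions are uniformly bounded. For $\epsilon\le1/2$, the function $\ell\mapsto\log\{(1-\epsilon)e^\ell+\epsilon\}$ has second derivative at least $\epsilon(1-\epsilon)e^{-|\ell|}$. Hence, for some constant $c_1>0$,
$$\exp\{(1-\epsilon)\ell_j+c_1\epsilon\ell_j^2\}\le(1-\epsilon)e^{\ell_j}+\epsilon .$$
The right side has conditional mean one given $X$. Condition on the covariates, and apply Markov's inequality with the count (8). With probability at least $1-1/n$, all $j$ satisfy
$$(1-\epsilon)\mathbb P_n\ell_j+c_1\epsilon\|\ell_j\|_n^2\le(L+\log n)/n .$$
Taking $\epsilon=n^{-1/4}$ and completing the square gives
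$$\max_j\{\mathbb P_n\ell_j+z\|\ell_j\|_nn^{-1/2}\}\le\frac{L+\log n}{(1-\epsilon)n}+\frac C{\epsilon n}=r+o(\delta_n).\tag{11}$$
Combining (9)–(11) proves the stated inequality. The limit of $Z_n$ follows from Lindeberg's theorem. ∎

### C. Proofs of Theorem 2 and Corollary 1

The next lemma applies the soft covering argument of Wyner (1975) and Han and Verdú (1993) to one confounder at a time. Selecting one column from each of $s$ groups is the construction used in sparse superposition codes (Joseph and Barron, 2012).

**Lemma 2 (Hiding Measured Confounders).** Let $Z,\xi_1,\dots,\xi_s$ be independent, and let $S=S(Z,\xi_1,\dots,\xi_s)\in\Delta$. Define
$$S_k=E(S\mid Z,\xi_1,\dots,\xi_k),\qquad I_k=E\,\mathrm{KL}(S_k\|S_{k-1}).$$
For each unit, record $Z$, $O$, and $M$ independent copies $\xi_{k1},\dots,\xi_{kM}$ of each $\xi_k$. For $J\in\{1,\dots,M\}^s$, let $Q_J$ draw $O$ from $S(Z,\xi_{1J_1},\dots,\xi_{sJ_s})$. Let $Q_0$ draw $O$ from $S_0(Z)$. If $\eta\in(0,1)$ and $nI_k\le(1-\eta)\log M$ for all $k$, then
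$$\mathrm{TV}\Big(M^{-s}\sum_JQ_J^{\otimes n},\ Q_0^{\otimes n}\Big)\le2sM^{-\eta^2/C}.$$

*Proof.* Interpolate through the mixtures that draw $O$ from $S_k$, for $k=0,\dots,s$. By convexity of total variation, it suffices to compare levels $k-1$ and $k$ with $J_1,\dots,J_{k-1}$ fixed.

The likelihood ratio is $M^{-1}\sum_l\Lambda_l$. Here $\Lambda_l$ is the product over units of $\lambda=S_k(O)/S_{k-1}(O)$, evaluated with the copy $\xi_{kl}$. Under level $k-1$, condition on everything except the copies of $\xi_k$. The $\Lambda_l$ are then i.i.d. with mean one.

Truncate them at $\tau=M^{1-\eta/2}$. Each truncated variable has conditional variance at most $\tau$. For $\theta\in(0,1]$, it follows that
$$\mathrm{TV}=E\Big(1-M^{-1}\sum_l\Lambda_l\Big)_+\le E\Lambda_11\{\Lambda_1>\tau\}+(\tau/M)^{1/2}\le\tau^{-\theta}(E\lambda^{1+\theta})^n+M^{-\eta/4}.$$
The ratio $\lambda$ is bounded. Comparing second derivatives shows that, for a constant $C_1\ge1$,
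$$\lambda^{1+\theta}-1-(1+\theta)(\lambda-1)\le\theta(1+C_1\theta)(\lambda\log\lambda-\lambda+1).$$
Thus $E\lambda^{1+\theta}\le\exp\{\theta(1+C_1\theta)I_k\}$. With $\theta=\eta/(4C_1)$, the first term of the bound is at most $M^{-\theta\eta/4}$. Summing over $k$ completes the proof. ∎

**Lemma 3 (Embedding).** Suppose that Assumption 4 holds. Fix a sign and a distribution of $(X^\circ,O)$ with $\dim X^\circ\le d/2$ and $p(X^\circ)\in\Delta$. One can append at most $d/n$ covariates, independent of $O$ given $X^\circ$, with the following property. The distribution of the sample is within $o(1)$ in total variation of a mixture of sample distributions from $\mathcal P_\cap$, all having effect $\mu\pm B^\pm(\nu,r)+o(r)$. The errors are uniform in the initial distribution. The remaining coordinates of $X$ may be any variables that are independent of all others given $X^\circ$.

*Proof.* Let $\eta=(\log n/\log d)^{1/3}$ and $M=\lfloor d/(3sn)\rfloor$. For large $n$ we have $s\le n$, and hence $\log M\ge(1-\eta)\log d$.

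By concavity of $B^\pm$, there is a spread with information at most $(1-2\eta)r$ that shifts the effect by $\pm B^\pm(\nu,r)+o(r)$. Realize it as $S(X^\circ,\xi)$, with $\xi$ uniform on $[0,1]$. Let $G$ be an independent uniform label in $\{1,\dots,s\}$. Apply Lemma 2 with $Z=(X^\circ,G)$ and $S=S(X^\circ,\xi_G)$, including any remaining coordinates in $Z$.

Here $S_k=S$ if $G\le k$, and $S_k=p(X^\circ)$ otherwise. Therefore
$$nI_k\le(1-2\eta)nr/s\le(1-\eta)\log M .$$
The bound in Lemma 2 tends to zero because $\eta^2\log d/\log n\to\infty$.

For each pair $(k,l)$, append three covariates: $1\{G=k\}$ times the logits of the coordinates $\pi,m_0,m_1$ of $S(X^\circ,\xi_{kl})$. Under $Q_J$, each of the three logits is a sum of $s$ of these covariates. Draw the potential outcomes independently of $T$ given $X$. Then $Q_J\in\mathcal P_\cap$, and its effect is $EF(S)$. The observed data are a function of the data in Lemma 2, so total variation cannot increase. ∎

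*Proof of Theorem 2.* For $|u|\le\log n$, define $P^u$ by the density
$$1+u\{g_{p(X^\circ)}(O)-\mu\}/(nV)^{1/2}$$
relative to the given distribution. Its conditional distribution $p_u$ satisfies $\|p_u-p\|=O(\log n/n^{1/2})$ uniformly. By (3), its effect is $\mu+u(V/n)^{1/2}+o(n^{-1/2})$.

The density of $X^\circ$ changes by a factor $1+o(1)$. Let $\nu_u$ be the distribution of $p_u(X^\circ)$ under $P^u$. Apply the Lipschitz property in Lemma 1 on a slightly larger compact set, together with Proposition 1(b). This gives $B^\pm(\nu_u,r)=B^\pm(\nu,r)+o(\delta_n)$.

Consider both signs and every $u$ in a grid of mesh $1/\log n$ on $[-\log n,\log n]$. For each choice, append the covariates that Lemma 3 provides for $P^u$, independently given $X^\circ$. This uses at most $d/2$ coordinates for large $n$. Fill the rest with zeros. This defines $P_n$, and we extend each $P^u$ in the same way.

Fix $u\ge0$ and choose grid points $u_n\to u$. Let $\mathcal E$ be the event in the theorem. Under each component of the mixture for $P^{u_n}$ with the plus sign, $\mathcal E$ implies that $\tilde\mu$ is below the true effect, once $n$ is large. Honesty and Lemma 3 give $P^{u_n}(\mathcal E)\le\alpha+o(1)$.

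The log likelihood ratio of the sample under $P^{u_n}$ against $P_n$ is $uZ_n-u^2/2+o_p(1)$. The Neyman–Pearson lemma now gives $P_n(\mathcal E)\le\Phi(u-z)+o(1)$. Lower bounds are treated with $-u$ and the minus sign. ∎

*Proof of Corollary 1.* By concavity, $B^+(\nu,\cdot)$ is continuous at $r_\infty$. Theorem 1(b) gives $\hat\mu^+\le\mu+B^+(\nu,r_\infty)+o_p(1)$. By Theorem 2 with $u=0$, any honest upper bound is below $\mu+B^+(\nu,r_\infty)-\epsilon$ with probability at most $\alpha+o(1)$. Changing $\alpha$ moves $\hat\mu^+$ by $O(n^{-1/2})$, so for $\hat\mu^+$ this probability tends to zero. The lower endpoint is symmetric. ∎

### D. Proof of Theorem 3

By passing to subsequences, we may assume that $r\to r_\infty\ge0$. Fix a small $\epsilon>0$.

**Lower bound.** Suppose that an estimator has radius $\chi$. Consider two mixtures whose components have effects $\mu_+$ and $\mu_-$, with $\mu_+-\mu_->2\chi$. Comparing the estimator with the midpoint gives a test between the mixtures with both error probabilities at most $\alpha$.

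If $r_\infty>0$, choose $\nu$ with $(B^++B^-)(\nu,r)\ge2(1-\epsilon)W(r)$. Apply Lemma 3 with both signs, appending both sets of covariates. The two mixtures are within $o(1)$ in total variation, so no such test exists. Hence $\chi_n(\mathcal P_\cap)\ge\{1-\epsilon-o(1)\}W(r)$. The sampling term is negligible in this case.

If $r_\infty=0$, let $p(X^\circ)$ equal a fixed interior point $q$ near $q^*$, chosen so that $\kappa(q)\ge(1-\epsilon)\kappa$ and $V^{1/2}\ge(1-\epsilon)\bar V^{1/2}$. Put $u=2(1-\epsilon)z$. Apply Lemma 3 with the plus sign to $P^u$ and with the minus sign to $P^0$, again appending both sets of covariates. Since $u<2z$, for large $n$ no test between the two mixtures has both errors at most $\alpha$. By (7),
$$2\chi_n(\mathcal P_\cap)\ge2\kappa(q)r+u(V/n)^{1/2}-o(\delta_n).$$
Letting $\epsilon\to0$ gives the claim in both cases.

Now suppose that $s^2\log d=o(n)$. We replace Lemma 3 in the last argument by a construction with uniform covariates. Let $q_n\to q$ be the distribution of $O$ under $P^u$ or $P^0$, and let $v$ be $v^+$ or $v^-$ from (6), respectively. Let $\phi$ map the three logits to the distribution of $O$. Let $\omega$ be the direction that its derivative at $\phi^{-1}(q)$ maps to $v$. With fair signs $\xi_k$, set
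$$S=\phi(\vartheta_n+t\bar\xi\omega),\qquad\bar\xi=s^{-1/2}\sum_k\xi_k,\qquad t^2=2(1-\epsilon)r .$$
We have $|t\bar\xi|\le(2sr)^{1/2}\to0$.

Choose the intercepts $\vartheta_n$ so that $ES=q_n$. This is possible by the intermediate value theorem, applied first to $\pi$ and then to $m_0$ and $m_1$. It gives $\vartheta_n\to\phi^{-1}(q)$. Uniformly in the signs and in $k$,
$$S_k-S_{k-1}=\xi_kts^{-1/2}\{v+o(1)\},$$
so $nI_k=\{1-\epsilon+o(1)\}\log d$. Also $S-q_n=t\bar\xi v+o(t)$ in $L^2$, so
$$EF(S)-F(q_n)=\pm\{1-\epsilon+o(1)\}\kappa(q)r .$$
Apply Lemma 2 with $M=\lfloor d/s\rfloor$ and $\eta=\epsilon/2$. Use the copies themselves as covariates, and fill any remaining coordinates with fair signs. The testing argument then applies, and we again let $\epsilon\to0$.

**Upper bound.** Rounding the correct model changes $\mu$ by $O(n^{-2})$. It changes the distribution of the sample by $O(1/n)$ in total variation. We may therefore assume that $p_i:=p(X_i)\in\mathcal C_j(X_i)$ for one candidate $j$ and all $i$.

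*A forecasting game.* For constants $\rho$ and $k$, define
$$\tilde\Gamma^\pm(q)=\min_{\|h\|\le k}\max_{p\in\Delta}\{\pm R(p,q)-\rho\,\mathrm{KL}(p\|q)-\langle h,p-q\rangle\},$$
$$D=\tfrac12\max_q(\tilde\Gamma^++\tilde\Gamma^-)(q),\qquad\zeta=\tfrac12(\tilde\Gamma^+-\tilde\Gamma^-).$$
The functions $\tilde\Gamma^\pm$ are continuous and decrease to $\Gamma_\rho^\pm$ as $k\to\infty$. By compactness, $D$ decreases to $\frac12\sup_q(\Gamma^+_\rho+\Gamma^-_\rho)(q)$.

If $r_\infty>0$, Proposition 1(c) lets us fix $\rho$ and $k$ with $D+\rho r_\infty\le W(r_\infty)+\epsilon$. If $r_\infty=0$, take $\rho=\kappa$ and $k=0$, so that $D=\zeta=0$.

Condition on $X_1,\dots,X_n$. Nature chooses one of the at most $e^L$ sequences of slices, indexed by $J$, and points $p_i$ in those slices. The observations $O_i\sim p_i$ are independent. The forecaster chooses $q_i\in\Delta$ as a function of $O_1,\dots,O_{i-1}$. Put
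$$b_n=\frac1n\sum_i\{R(p_i,q_i)-\zeta(q_i)\}.$$
The forecaster's loss is
$$\frac{(|b_n|-D-\rho L/n)_+}{\delta_n}+1\{r_\infty=0\}\Big[\frac1n\sum_i|R(p_i,q_i)|+\Big\{\frac1n\sum_ig_{q_i}(O_i)^2-\bar V\Big\}_+\Big].\tag{12}$$

*The Bayes loss.* Fix any prior for nature. Let $q_i$ be the predictive distribution of $O_i$ given the past. Let $\tilde p_i$ be its predictive distribution given the past and $J$. By convexity, $\tilde p_i$ lies in the same slice as $p_i$. As in Yang and Barron (1999), we use the chain rule:
$$\sum_i\log\frac{\tilde p_i(O_i)}{q_i(O_i)}=\log\frac{\text{posterior}(J)}{\text{prior}(J)}\le-\log\text{prior}(J).$$
The right side has mean at most $L$, and it exceeds $L+x$ with probability at most $e^{-x}$. The left side has compensator $\sum_i\mathrm{KL}(\tilde p_i\|q_i)$. Pinsker's inequality thus gives
$$\sum_iE\|\tilde p_i-q_i\|^2\le CL .$$
The martingale part of the left side therefore has variance at most $CL$, and
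$$E\Big\{\sum_i\mathrm{KL}(\tilde p_i\|q_i)-L\Big\}_+\le1+CL^{1/2}.\tag{13}$$

Put $f_i=g_{\tilde p_i}-g_{q_i}$, so that $\sum_iE\|f_i\|^2\le CL$. By (4), $R(p_i,q_i)=\langle f_i,p_i\rangle$ and $R(\tilde p_i,q_i)=\langle f_i,\tilde p_i\rangle$. Let $h_i^\pm$ attain the minimum defining $\tilde\Gamma^\pm(q_i)$. Then
$$\pm\{R(p_i,q_i)-\zeta(q_i)\}\le D+\rho\,\mathrm{KL}(\tilde p_i\|q_i)+\langle h_i^\pm,\tilde p_i-q_i\rangle\pm\langle f_i,p_i-\tilde p_i\rangle .\tag{14}$$

The sum $\sum_i\langle f_i,p_i-\tilde p_i\rangle$ is the difference of
$$\sum_i\{f_i(O_i)-\langle f_i,\tilde p_i\rangle\}\quad\text{and}\quad\sum_i\{f_i(O_i)-\langle f_i,p_i\rangle\}.$$
The first is a martingale given $J$, and the second is a martingale given nature's entire choice. The $L^2$ norm of the difference is therefore at most $CL^{1/2}$. In the same way, $\sum_i\langle h_i^\pm,\tilde p_i-q_i\rangle$ has $L^2$ norm at most $Ckn^{1/2}$.

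By (13) and (14), the first term of (12) has mean at most
$$C(1+L^{1/2}+kn^{1/2})/(n\delta_n)=o(1).$$
If $r_\infty=0$, the second term has mean at most $C(L/n)^{1/2}=o(1)$. The third has mean $O(n^{-1/2})$, because $O_i$ has conditional distribution $q_i$ given the past and $\langle g_{q_i}^2,q_i\rangle\le\bar V$. These bounds are uniform in the prior and the covariates.

Both players have compact spaces of pure strategies, and the expected loss is continuous. The minimax theorem, applied to mixed strategies, gives a randomized forecaster whose expected loss is $o(1)$ for every choice of nature. For each $n$, only finitely many different games arise as the covariates vary. We fix one such forecaster for each.

*The estimator.* Let $\hat\mu_0=n^{-1}\sum_i\{g_{q_i}(O_i)+\zeta(q_i)\}$. Then $\hat\mu_0-\mu=n^{-1/2}\mathcal M_n-b_n$, where
$$\mathcal M_n=n^{-1/2}\sum_i\{F(p_i)-\mu\}+n^{-1/2}\sum_i\{g_{q_i}(O_i)-\langle g_{q_i},p_i\rangle\}.$$
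Reveal in turn the $X_i$, the forecaster's randomization, and the $O_i$. In this filtration, $\mathcal M_n$ is the final value of a martingale with $2n$ increments of size $O(n^{-1/2})$. Along any sequence in $\mathcal P_\cup$, (8) and (12) give
$$|b_n|\le D+\rho r+o_p(\delta_n).$$
If $r_\infty>0$, it follows that $|\hat\mu_0-\mu|\le W(r_\infty)+\epsilon+o_p(1)$, as required.

If $r_\infty=0$, the predictable variation of $\mathcal M_n$ is
$$\operatorname{Var}F(p(X))+\frac1n\sum_i\{\langle g_{q_i}^2,p_i\rangle-\langle g_{q_i},p_i\rangle^2\}.$$
Recall that $\langle g_{q_i},p_i\rangle=F(p_i)-R(p_i,q_i)$. By (12) and the law of large numbers, the predictable variation equals $\hat v+o_p(1)$, where
$$\hat v=\frac1n\sum_ig_{q_i}(O_i)^2-\hat\mu_0^2\le\bar V+o_p(1).$$
With new independent fair signs $\xi_i$, define
$$\hat\mu=\hat\mu_0+(\bar V-\hat v)_+^{1/2}\,n^{-1}\sum_i\xi_i .$$
The extended martingale has increments $O(n^{-1/2})$, and its predictable variation tends in probability to $\bar V$. By the martingale central limit theorem (Hall and Heyde, 1980, Corollary 3.1), it converges in distribution to $N(0,\bar V)$.

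Since $|b_n|\le\kappa r+o_p(\delta_n)$, both tail probabilities of $\hat\mu-\mu$ at radius $\kappa r+z(\bar V/n)^{1/2}+\epsilon\delta_n$ are eventually below $\alpha$. This holds along every sequence in $\mathcal P_\cup$, and hence uniformly. Finally, $W(r)=\{1+o(1)\}\kappa r$ by Proposition 1(c). ∎

### E. Proof of Theorem 4

If $F$ is affine on a convex set, its tangent plane at any point of that set agrees with $F$ on the set. Thus (4) holds. Proposition 1(b), Lemmas 1 and 2, and the proof of Theorem 1 use only (4), smoothness, $|R|\le\kappa\,\mathrm{KL}$, and the number of candidates. They apply with $L=\log N$.

In Lemma 3, take $s=1$ and $M=\lfloor N/n\rfloor$, and replace $d$ by $N$ in the definition of $\eta$. Append the copies $\xi_{1l}$ themselves, and use the single points $S(X^\circ,\xi_{1l})$ as candidates. The proof of Theorem 2 uses $O(\log^2n)$ such collections, hence at most $N$ candidates for large $n$. The rest of that proof uses only the bound $|R(p,q)|\le C\|p-q\|^2$ in place of (3). ∎
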